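\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\Bu}{B_u}
\newcommand{\K}{\mathbb K}
\newcommand{\N}{\mathbb N}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Bijective rigidity beyond Hilbert space]
{Bijective rigidity beyond Hilbert space: uniform Roe algebras and the quasi-equivalence problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that uniform Roe algebras over Banach spaces with unconditional bases are rigid: any algebra isomorphism forces the underlying uniformly locally finite coarse spaces to be bijectively coarsely equivalent and, if they are connected, the bases to be equivalent up to a permutation. This settles the nonisometric rigidity problem for $\ell^p$ uniform Roe algebras. For nuclear Fr\'echet spaces, the corresponding assertion is the quasi-equivalence conjecture, which we disprove. The same construction disproves Bessaga's conjecture and solves Pe\l czy\'nski's problem: a complemented subspace of a nuclear Fr\'echet space with a basis need not have a basis.
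\end{abstract}

\maketitle

\section{Introduction}

A uniform Roe algebra is built from two ingredients: a coarse structure, which says which matrices are local, and a sequence space on which these matrices act. Let $(X,\cE)$ be a uniformly locally finite coarse space. By a \emph{sequence space over $X$} we mean a complex Banach space $E$ with a normalized unconditional basis $(e_x)_{x\in X}$ on which the partial translations of $X$ are bounded. Examples are $\ell^p(X)$ for $1\le p<\infty$, $c_0(X)$, and every other space with a symmetric basis. The uniform Roe algebra $\Bu(X,E)$ is the norm closure of the operators on $E$ whose matrices are supported on an entourage. For $E=\ell^2(X)$ it is the usual $C^*$-algebra $C_u^*(X)$. The rigidity problem asks whether the algebra remembers its ingredients.

\begin{prob}[Rigidity problem]\label{prob:rigidity}
Suppose that $\Bu(X,E)\cong\Bu(Y,F)$ as algebras. Must $X$ and $Y$ be bijectively coarsely equivalent? If they are connected, must the bases of $E$ and $F$ be equivalent up to a permutation?
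\end{prob}

On Hilbert space the answer is known. \v{S}pakula and Willett \cite{SW13} obtained a coarse equivalence for metric spaces with property~A, and Baudier, Braga, Farah, Khukhro, Vignati, and Willett \cite{BBFKVW22} removed that hypothesis. Vignati \cite{Vig26} made the equivalence bijective. General coarse spaces were studied in \cite{BF21,BFV22}, and Zhang \cite{Zha26} proved bijective rigidity for all uniformly locally finite ones. Outside Hilbert space, Chung and Li \cite{CL18} treated \emph{isometric} isomorphisms for $\ell^p$ with $p\ne2$, where surjective isometries are weighted permutations. Braga and Vignati \cite{BV20} studied embeddings of these algebras, and Braga \cite{Bra21} considered general bases and isomorphisms respecting additional structure, such as the order. As far as we know, Problem~\ref{prob:rigidity} has remained open for $\ell^p$ with $p\ne2$, even for metric spaces.

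One step beyond Banach spaces, the problem turns into a much older one. Let $E$ be a nuclear Fr\'echet space with a basis, give the index set its smallest connected coarse structure, and take closures in the topology of bounded convergence. The resulting algebra consists of all continuous operators on $E$, whichever basis was used. Two bases $(f_n)$ and $(g_n)$ are called \emph{quasi-equivalent} if some automorphism of $E$ sends $f_n$ to $c_ng_{\pi(n)}$ for all $n$, where the $c_n$ are scalars and $\pi$ is a permutation. The second half of Problem~\ref{prob:rigidity} thus becomes the following question, which goes back to Dragilev \cite{Dra60} and Mityagin \cite{Mit61}; see \cite{Zob00} for its history.

\begin{prob}[Quasi-equivalence problem]\label{prob:qe}
Are any two bases of a nuclear Fr\'echet space quasi-equivalent?
\end{prob}

The two problems have developed along similar lines. By selecting large coefficients of the transition matrix, Dragilev \cite{Dra65} showed that two bases can always be compared through a finite-to-one map of the indices. This is the counterpart of a coarse equivalence, and the difficulty is again to find a bijection. Mityagin found one for power series spaces \cite{Mit61}, and used Hall's marriage theorem to treat general Hilbert scales \cite{Mit71}. Crone and Robinson \cite{CR75} and Kondakov \cite{Kon74} settled the case of spaces with a regular basis. Two companion questions concern a complemented subspace of a nuclear Fr\'echet space with a basis. Bessaga \cite{Bes68} conjectured that, if such a subspace has a basis, then it is isomorphic to the closed span of part of the given basis. Pe\l czy\'nski \cite{Pel70} asked whether it always has a basis; Dronov and Kaplitskii \cite{DK18} proved that it does for K\"othe spaces of class $(d_1)$. We are not aware of an earlier solution of any of these three questions in general.

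We answer Problem~\ref{prob:rigidity} positively and all three Fr\'echet space questions negatively.

\begin{thm}\label{thm:banach}
Let $E$ and $F$ be sequence spaces over uniformly locally finite coarse spaces $(X,\cE)$ and $(Y,\cF)$. If $\Bu(X,E)\cong\Bu(Y,F)$ as complex algebras, then there is a bijective coarse equivalence $b:X\to Y$. If $X$ is connected, $b$ can be chosen so that $e_x\mapsto e_{b(x)}$ extends to an isomorphism $E\to F$.
\end{thm}

\begin{thm}\label{thm:frechet}
The following hold over both the real and the complex numbers.
\begin{enumerate}
\item[(a)] There is a nuclear Fr\'echet space with two bases that are not quasi-equivalent.
\item[(b)] There is a nuclear Fr\'echet space with a basis and a topological direct sum decomposition $E_1\oplus E_2$ of it such that $E_1$ has a basis but is not isomorphic to the closed span of any part of the given basis, while $E_2$ has no basis.
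\end{enumerate}
\end{thm}

The proof of Theorem~\ref{thm:banach} follows the outline of \cite{Zha26}, with two changes. The isomorphism is implemented by an invertible operator $U$, but the products $U_{yx}(U^{-1})_{xy}$ are no longer positive. We find large ones by a small-ball estimate for quadratic Rademacher polynomials. The more serious obstacle is that the bijection in \cite{Zha26} comes from Kadison--Singer paving, which is a theorem about Hilbert space. We apply it in an auxiliary Hilbert norm obtained by a change of density. This leaves two error terms, one small in the Hilbert norm and the other small in the norm of $E$. Both are small in an interpolation norm, and Hall's condition follows.

For Theorem~\ref{thm:frechet} we make Hall's condition fail. We construct a finite-dimensional space, with a scale of weighted norms, whose identity is a sum
\[
1=T+G'+G''.
\]
Here $T$ factors through a space of much smaller dimension, while $G'$ and $G''$ gain many indices on two different stretches of the scale. No term loses more than two indices anywhere. The decomposition comes from a telescoping product associated with several partitions of the basis, and Ramsey's theorem supplies weights adapted to all the partitions at once. It lets us move many basis vectors through a bottleneck that no permutation can pass.

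Section~\ref{sec:prelim} contains preliminaries. Sections~\ref{sec:spatial}--\ref{sec:coarse} construct a coarse equivalence, and Section~\ref{sec:bijective} completes the proof of Theorem~\ref{thm:banach}. Sections~\ref{sec:ramsey}--\ref{sec:kothe} prove Theorem~\ref{thm:frechet} and can be read independently.

\section{Coarse spaces and sequence spaces}\label{sec:prelim}

We use the terminology of \cite[Section~2]{Zha26}. A coarse structure $\cE$ on $X$ is a family of subsets of $X\times X$, the \emph{entourages}, that contains the diagonal and is stable under subsets, finite unions, inverses, and compositions. It is \emph{uniformly locally finite} if the sections of each entourage have bounded cardinality. Two points lie in the same \emph{component} if some entourage contains the pair, and $X$ is \emph{connected} if there is only one component. We write
\[
S[A]=\{x':(x,x')\in S\text{ for some }x\in A\}.
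\]
A map is \emph{controlled} if it sends entourages to entourages. Two maps $f,f'$ are \emph{close}, written $f\sim f'$, if the pairs $(f(x),f'(x))$ form an entourage. A \emph{bijective coarse equivalence} is a controlled bijection with controlled inverse.

A \emph{matching} is a relation on which both coordinate projections are injective. A relation whose sections have at most $d$ elements is a union of $d$ matchings \cite[Lemma~2.3]{Zha26}. A \emph{partial translation} is the $0$--$1$ matrix of an entourage that is a matching.

Let $E$ be a sequence space over $X$. After an equivalent renorming, each $h\in\ell^\infty(X)$ acts diagonally with norm $\|h\|_\infty$. We write $e_x^*$ for the coordinate functionals, $T_{xx'}=e_x^*(Te_{x'})$ for matrix entries, $e_{xx'}$ for matrix units, and $\chi_A$ for coordinate projections. A matrix is \emph{controlled} if its entries are bounded and its support is an entourage. Such a matrix is a finite sum of diagonal operators times partial translations, so it is bounded on $E$.

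\begin{lem}\label{lem:basic}
Let $E$ and $F$ be sequence spaces over $X$ and $Y$.
\begin{enumerate}
\item[(i)] If $\xi\in E$ and $\eta\in E^*$, then $\sum_x|\eta(e_x)e_x^*(\xi)|\le\|\eta\|\|\xi\|$.
\item[(ii)] If $T:E\to F$ is bounded, then the restriction of its matrix to any matching has norm at most $\|T\|$.
\item[(iii)] If $T\in\Bu(X,E)$ and $c>0$, then $\{(x,x'):|T_{xx'}|\ge c\}\in\cE$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), apply $\eta$ to $h\xi$ for a suitable unimodular $h$. For (ii), we may assume that the matching $\{(y_i,x_i)\}$ is finite. The restriction is then the average of $(\sum_i\varepsilon_ie_{y_iy_i})T(\sum_i\varepsilon_ie_{x_ix_i})$ over all signs. The set in (iii) lies in the support of any controlled matrix at distance less than $c$ from $T$.
\end{proof}

We need two paving results. The first is \cite[Lemma~5.1]{Zha26}. The second is the theorem of Marcus, Spielman, and Srivastava \cite[Theorem~6.1]{MSS15}, in the form given in \cite[Lemma~7.1]{Zha26}.

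\begin{lem}\label{lem:l1paving}
Let $(c_{ij})_{i,j\in I}$ have uniformly bounded absolute row and column sums, and let $\delta>0$. There is a finite partition of $I$ such that $\sum_{j\in I',\,j\ne i}|c_{ij}|<\delta$ for every class $I'$ and every $i\in I'$.
\end{lem}

\begin{lem}\label{lem:mss}
For each $\delta>0$ there is $r\in\N$ such that every zero-diagonal operator $T$ on $\ell^2(I)$ satisfies $\|\sum_{i\le r}\chi_{I_i}T\chi_{I_i}\|\le\delta\|T\|$ for some partition $I=I_1\sqcup\dots\sqcup I_r$.
\end{lem}

\section{Minimal idempotents and spatial implementation}\label{sec:spatial}

For a component $C$ of $X$, let $E_C=\chi_CE$. Every element of $\Bu(X,E)$ is block diagonal with respect to these subspaces.

\begin{prop}\label{prop:spatial}
Let $\Phi:\Bu(X,E)\to\Bu(Y,F)$ be an algebra isomorphism. Then $\Phi$ and $\Phi^{-1}$ are bounded. Moreover, there are a bijection $C\mapsto C'$ between the components and isomorphisms $U_C:E_C\to F_{C'}$ such that
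\[
\|U_C\|\le\|\Phi\|,\qquad \|U_C^{-1}\|\le\|\Phi^{-1}\|,\qquad
U_C\,a|_{E_C}=\Phi(a)U_C\quad(a\in\Bu(X,E)).
\]
\end{prop}

\begin{proof}
Write $\mathcal A$ and $\mathcal B$ for the two algebras. A rank-one idempotent $p\in\mathcal A$ satisfies $p\mathcal Ap=\mathbb Cp$. Conversely, suppose that a nonzero idempotent $p$ satisfies this identity, and choose $p_{xx'}\ne0$. Then $pe_{x'x}p$ is a rank-one multiple of $p$, so $p$ has rank one. Hence $\Phi$ and $\Phi^{-1}$ preserve rank-one idempotents.

Each rank-one idempotent is supported on one component. For two of them, $p\mathcal Ap'$ has dimension one if the components agree and is zero otherwise. This gives the bijection $C\mapsto C'$. It also shows that
\[
a\longmapsto e_{yy}\Phi(a)e_{y'y'}
=\Phi\bigl(\Phi^{-1}(e_{yy})\,a\,\Phi^{-1}(e_{y'y'})\bigr)
\]
is continuous for all $y,y'$. The closed graph theorem makes $\Phi$ bounded, and likewise $\Phi^{-1}$.

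Fix $x\in C$ and write $\Phi(e_{xx})=\xi\otimes\eta$ with $\xi\in F_{C'}$, $\eta\in F^*$, and $\|\eta\|=1$. Then $\Phi$ maps
\[
\mathcal Ae_{xx}=\{\zeta\otimes e_x^*:\zeta\in E_C\}
\quad\text{onto}\quad
\mathcal B(\xi\otimes\eta)=\{\zeta\otimes\eta:\zeta\in F_{C'}\}.
\]
The formula $\Phi(\zeta\otimes e_x^*)=U_C\zeta\otimes\eta$ defines the required operator.
\end{proof}

Replace $E$ and $F$ by the $\ell^2$-sums of their component subspaces. This changes nothing if $X$ is connected, and it never increases the norm of a block diagonal operator. Then $U=\bigoplus_CU_C:E\to F$ has a bounded inverse $V$, and
\begin{equation}\label{eq:conj}
UaV\in\Bu(Y,F),\qquad Va'U\in\Bu(X,E)
\end{equation}
for all controlled matrices $a$ on $X$ and $a'$ on $Y$. We shall use nothing else about $\Phi$. We may assume that $X$ and $Y$ are nonempty. Fix $K\ge\max\{\|U\|,\|V\|\}$ and put
\[
w_{xy}=U_{yx}V_{xy}.
\]
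By Lemma~\ref{lem:basic}(i), the absolute row and column sums of $(w_{xy})$ are at most $K^2$.

\section{A random sign lemma}\label{sec:random}

As in \cite[Section~4]{Zha26}, we find large coefficients by conjugating a random diagonal operator.

\begin{lem}\label{lem:random}
We have $\inf_y\sup_x|w_{xy}|>0$ and $\inf_x\sup_y|w_{xy}|>0$.
\end{lem}

\begin{proof}
Let $c$ be a polynomial of degree at most two in independent random signs, or a uniform limit of such polynomials. Bonami's inequality \cite[Chapter~9]{OD14} says that $\|c\|_4\le3\|c\|_2$, so $\|c\|_2\le9\|c\|_1$ by H\"older's inequality. By the Paley--Zygmund inequality, $|c|\ge\frac12\mathbb E|c|$ with probability at least $1/324$. Therefore
\begin{equation}\label{eq:smallball}
\min\{|\mathbb Ec|,\theta\}\le648\,\mathbb E\min\{|c|,\theta\},\qquad\theta>0.
\end{equation}

By symmetry it suffices to prove the first assertion. Suppose that $m_n=\sup_x|w_{xy_n}|\to0$ for some sequence $(y_n)$. Give $\{\pm1\}^X$ its Haar measure, regard its elements $\varepsilon$ as diagonal operators, and set
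\[
T=U\varepsilon V,\qquad c_{yz}=T_{yz}T_{zy}.
\]
The series $T_{zy}=\sum_x\varepsilon_xU_{zx}V_{xy}$ converges absolutely, so \eqref{eq:smallball} applies to $c_{yz}$, and
\begin{equation}\label{eq:mean}
|\mathbb Ec_{y_nz}|=\Bigl|\sum_xw_{xy_n}w_{xz}\Bigr|\le K^2m_n.
\end{equation}
For $N\subseteq Y$, Lemma~\ref{lem:basic}(i) gives
\begin{equation}\label{eq:tail}
\sum_{z\notin N}|c_{yz}|\le K^2\|\chi_{Y\setminus N}Te_y\|.
\end{equation}
For fixed $y$ the vectors $Te_y$ form a compact set, so $\sum_z|c_{yz}|$ converges uniformly in $\varepsilon$. Since $T^2=1$, we obtain $\sum_z\mathbb Ec_{yz}=1$.

Consider the measurable functions
\[
\psi_\theta(\varepsilon)=\sup_n\sum_z\min\{|c_{y_nz}|,\theta\}\le K^4.
\]
Fix $\varepsilon$ and $\delta>0$. By \eqref{eq:conj}, $T$ is within $\delta$ of a matrix with at most $d$ nonzero entries in each column, for some $d$. Then \eqref{eq:tail} gives $\psi_\theta(\varepsilon)\le d\theta+K^2\delta$. Thus $\psi_\theta\to0$ pointwise as $\theta\to0$, and dominated convergence provides $\theta>0$ with $648\,\mathbb E\psi_\theta<1$. If $K^2m_n\le\theta$, then \eqref{eq:mean} and \eqref{eq:smallball} yield
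\[
1\le\sum_z|\mathbb Ec_{y_nz}|
=\sum_z\min\{|\mathbb Ec_{y_nz}|,\theta\}
\le648\,\mathbb E\psi_\theta<1,
\]
a contradiction.
\end{proof}

Choose $\gamma>0$ below both infima and let
\[
\mathcal R=\{(x,y):|w_{xy}|\ge\gamma\}.
\]
All sections of $\mathcal R$ are nonempty and have at most $K^2/\gamma$ elements. On $\mathcal R$, both $|U_{yx}|$ and $|V_{xy}|$ are at least $\gamma/K$. By Lemma~\ref{lem:basic}(ii),
\begin{equation}\label{eq:transport}
e_{x_i}\mapsto e_{y_i}\ \text{ and }\ e_{y_i}\mapsto e_{x_i}
\ \text{ are bounded for each matching }\{(x_i,y_i)\}\subseteq\mathcal R.
\end{equation}
Select maps $f:X\to Y$ and $g:Y\to X$ with $(x,f(x))\in\mathcal R$ and $(g(y),y)\in\mathcal R$.

\section{The coarse equivalence}\label{sec:coarse}

With \eqref{eq:transport} available, the argument of \cite[Section~6]{Zha26} adapts to our setting.

\begin{prop}\label{prop:coarse}
The maps $f$ and $g$ are controlled, $f\circ g\sim\id_Y$, and $g\circ f\sim\id_X$.
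\end{prop}

\begin{proof}
Fix $S\in\cE$, and let $(y_i,x_i,x_i',y_i')_{i\in I}$ list the quadruples with $(x_i,x_i')\in S$ and $(x_i,y_i),(x_i',y_i')\in\mathcal R$. We claim that $\{(y_i,y_i'):i\in I\}\in\cF$. The claim shows that $f$ is controlled and, when $S$ is the diagonal, that $f\circ g\sim\id_Y$. The rest follows by symmetry.

Each quadruple shares a coordinate with boundedly many others. After a finite partition of $I$, we may thus assume that all four coordinates are injective functions of $i$. The partial translation $a:e_{x_j'}\mapsto e_{x_j}$ is bounded, as is its reverse. By \eqref{eq:transport}, so is $a':e_{y_j}\mapsto e_{y_j'}$. Put $c_{ij}=U_{y_ix_j}V_{x_j'y_i'}$. Lemma~\ref{lem:basic}(i) gives
\[
\sum_j|c_{ij}|\le K^2\|a\|,\qquad \sum_i|c_{ij}|\le K^2\|a'\|,
\]
while $|c_{ii}|\ge\gamma^2/K^2$. Apply Lemma~\ref{lem:l1paving} with $\delta=\gamma^2/(2K^2)$. For a class $I'$, let $a_{I'}$ be the partial translation of $\{(x_j,x_j'):j\in I'\}$. Then
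\[
|(Ua_{I'}V)_{y_iy_i'}|=\Bigl|\sum_{j\in I'}c_{ij}\Bigr|\ge\delta,\qquad i\in I'.
\]
The claim follows from \eqref{eq:conj} and Lemma~\ref{lem:basic}(iii).
\end{proof}

\section{Change of density and the passage to a bijection}\label{sec:bijective}

The next lemma is a finite-dimensional form of a change of density due to Johnson and Jones \cite{JJ78} for $L^p$; see \cite{KLW23} for general function spaces.

\begin{lem}\label{lem:density}
There is a universal constant $C_0$ with the following property. Let $Z$ be finite, and let $T$ have norm at most $K>0$ for a $1$-unconditional norm on $\mathbb C^Z$. Then $T$ has norm at most $C_0K$ on $\ell^2(Z,\mu)$ for some weight $\mu:Z\to(0,\infty)$.
\end{lem}

\begin{proof}
Krivine's inequality \cite[Theorem~1.f.14]{LT79}, applied to real and imaginary parts, gives a universal $C_1$ with
\[
\Bigl\|\Bigl(\sum_i|T\xi_i|^2\Bigr)^{1/2}\Bigr\|
\le C_1K\Bigl\|\Bigl(\sum_i|\xi_i|^2\Bigr)^{1/2}\Bigr\|
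\]
for all finite families $(\xi_i)$. Take $C_0>C_1$. The convex hull in $\mathbb R^Z$ of
\[
\{|T\xi|^2-(C_0K)^2|\xi|^2:\|\xi\|=1\}
\]
is then compact and disjoint from $[0,\infty)^Z$. By separation, some $\mu\ge0$ has strictly negative pairing with all its elements. By compactness, the same holds for a small strictly positive perturbation of $\mu$.
\end{proof}

\begin{prop}\label{prop:hall}
There is $S\in\cF$ such that $|S[f(A)]|\ge|A|$ for every finite $A\subseteq X$.
\end{prop}

\begin{proof}
A \emph{window} is a pair of finite sets $X_0\subseteq X$ and $Y_0\subseteq Y$ with $f(X_0)\subseteq Y_0$. A weight $\mu$ on $X_0\sqcup Y_0$ is \emph{admissible} if the compressions of $U$ and $V$ to the window have norm at most $C_0K$ for the weighted Hilbert norms $\|\cdot\|_\mu$. Such weights exist by Lemma~\ref{lem:density}, applied to $(\xi,\eta)\mapsto(\chi_{X_0}V\eta,\chi_{Y_0}U\xi)$ and the norm $\max\{\|\xi\|_E,\|\eta\|_F\}$.

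Define $J:E\to F$ by
\[
Je_x=V_{xf(x)}^{-1}\,e_{f(x)}=w_{xf(x)}^{-1}U_{f(x)x}\,e_{f(x)}.
\]
The graph of $f$ is a union of at most $K^2/\gamma$ matchings. Hence Lemma~\ref{lem:basic}(ii) gives $\|J\|\le K^2\gamma^{-2}\|U\|$, and the same argument works for weighted Hilbert norms. Consequently, one constant $C\ge1$ bounds the norms of $U$, $V$, $J$, and $VJ-1$, and also the norms of their compressions to any window with any admissible weight.

For a partition $X=X_1\sqcup\dots\sqcup X_r$, set
\[
\Delta=\sum_{i=1}^r\chi_{X_i}(VJ-1)\chi_{X_i}.
\]
Averaging over signs shows that $\|\Delta\|\le C$ on $E$. Call the partition \emph{good} for a window if
\begin{equation}\label{eq:good}
\|\chi_{X_0}\Delta\chi_{X_0}\|_\mu\le\frac1{16C}
\end{equation}
for some admissible $\mu$. Since $VJ-1$ has zero diagonal, Lemma~\ref{lem:mss} provides a good partition for each window, with $r$ depending only on $C$. Being good depends only on the restriction of the partition to $X_0$, and it passes to smaller windows. By compactness of $\{1,\dots,r\}^X$, one partition is good for every window. Fix it.

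We have
\[
U(1+\Delta)=\sum_{i=1}^r(U\chi_{X_i}V)J\chi_{X_i},
\]
and each $U\chi_{X_i}V$ lies in $\Bu(Y,F)$. Put $\delta=1/(64C^3)$. Approximating these $r$ operators by controlled matrices, we find $S\in\cF$ such that
\[
\|\chi_{Y\setminus S[f(A)]}U(1+\Delta)\chi_A\|<\delta
\]
for every $A\subseteq X$.

Now let $A$ be finite and put $N=S[f(A)]$. For a large enough finite set $X_0\supseteq A$, the operator $W=U\chi_{X_0}(1+\Delta)\chi_A$ still satisfies $\|\chi_{Y\setminus N}W\|<\delta$. Choose $\mu$ as in \eqref{eq:good} for the window $(X_0,N\cup f(X_0))$. Since $VU=1$, on $\mathbb C^A$ we have
\begin{equation}\label{eq:factor}
\chi_AV\chi_NW=1+\Delta_A-\Theta,
\end{equation}
where $\Delta_A=\chi_A\Delta\chi_A$ and $\Theta=\chi_AV\chi_{Y\setminus N}W$. The left side is a product of compressions to the window, so its $\mu$-norm is at most $2C^2$. Thus
\[
\|\Delta_A\|_E\le C,\qquad \|\Delta_A\|_\mu\le\frac1{16C},\qquad
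\|\Theta\|_E\le C\delta,\qquad \|\Theta\|_\mu\le4C^2.
\]
Give $\mathbb C^A$ the complex interpolation norm halfway between these two norms. The resulting operator norm is at most the geometric mean of the two operator norms \cite[Theorem~4.1.2]{BL76}. Both $\Delta_A$ and $\Theta$ therefore have norm at most $1/4$, and the operator \eqref{eq:factor} is invertible. It factors through $\mathbb C^N$, so $|N|\ge|A|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:banach}]
Hall's theorem for families of finite sets and Proposition~\ref{prop:hall} give an injection $f'\sim f$. By symmetry there is an injection $g'\sim g$. The Cantor--Bernstein construction produces a bijection $b:X\to Y$ such that, for each $x$, either $b(x)=f'(x)$ or $x=g'(b(x))$. Since $f\circ g'\sim\id_Y$, we get $b\sim f$. Then $g\circ b\sim\id_X$, so $b^{-1}\sim g$. By Proposition~\ref{prop:coarse}, both $b$ and $b^{-1}$ are controlled.

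Split $X$ into finitely many sets on which $f$ is injective. On each of them, $e_x\mapsto e_{b(x)}$ is the composition of a map from \eqref{eq:transport} with a partial translation, and so it is bounded. The inverse is treated in the same way. If $X$ is connected, the norms involved are the original ones.
\end{proof}

\section{A Ramsey packing lemma}\label{sec:ramsey}

We turn to Theorem~\ref{thm:frechet} and discard the notation of the preceding sections. Write $[n]=\{1,\dots,n\}$, and let $[\N]^L$ be the set of $L$-element sets of positive integers. If $S=\{s_1<\dots<s_n\}$ and $\tau\subseteq[n]$, put $S_\tau=\{s_k:k\in\tau\}$.

The lemma below gives one finite family of $L$-sets that can be almost tiled by copies of any prescribed order pattern. It rests on the existence of random increasing sequences whose subsequences of a given length have nearly the same law. Such sequences were constructed by Jakobsen, S\o rensen, and Conitzer \cite{JSC16}; we include a short existence proof. Our use of interlacing patterns was suggested by Kalton's graphs \cite{Kal07}.

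\begin{lem}\label{lem:packing}
Let $L,m\in\N$. There are a nonempty finite set $A$ and a map $\Sigma:A\to[\N]^L$ with the following property. For every partition $[mL]=\tau_1\sqcup\dots\sqcup\tau_m$ into $L$-element sets, $A$ can be partitioned into at most $2|A|/m$ cells, each of which is a singleton or has the form $\{x_1,\dots,x_m\}$ with
\begin{equation}\label{eq:pattern}
(\Sigma(x_1),\dots,\Sigma(x_m))=(S_{\tau_1},\dots,S_{\tau_m})
\quad\text{for some }S\in[\N]^{mL}.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal T$ be the set of $L$-element subsets of $[mL]$, and fix $\tau_0\in\mathcal T$. For a finitely supported probability measure $\mu$ on $[\N]^{mL}$, let $\mu_\tau$ be its image under $S\mapsto S_\tau$. The vectors $(\mu_\tau-\mu_{\tau_0})_{\tau\in\mathcal T}$ form a convex subset of the real Banach space $\ell^1(\mathcal T\times[\N]^L)$.

We claim that its closure contains $0$. Otherwise the Hahn--Banach theorem gives bounded functions $\varphi_\tau:[\N]^L\to\mathbb R$ such that
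\[
\sum_{\tau\in\mathcal T}\bigl(\varphi_\tau(S_\tau)-\varphi_\tau(S_{\tau_0})\bigr)\ge1
\qquad\text{for all }S\in[\N]^{mL}.
\]
By Ramsey's theorem, there is an $S$ on whose $L$-element subsets every $\varphi_\tau$ oscillates by less than $1/|\mathcal T|$. This is a contradiction.

Choose $\mu$ with rational weights and $\|\mu_\tau-\mu_{\tau_0}\|_1<m^{-2}$ for all $\tau$. It is the law of $S^\omega$ for some family $(S^\omega)_{\omega\in\Omega}$, with $\omega$ uniform in a finite set $\Omega$. For each $\tau$, pairing equal values gives a permutation $\rho_\tau$ of $\Omega$ such that
\[
S^{\rho_\tau(\omega)}_{\tau_0}=S^\omega_\tau
\]
with at most $m^{-2}|\Omega|$ exceptions. Set $A=\Omega\times[m]$ and $\Sigma(\omega,i)=S^\omega_{\tau_0}$.

Given $\tau_1,\dots,\tau_m$, the sets $\{(\rho_{\tau_i}(\omega),i):i\in[m]\}$, for $\omega\in\Omega$, partition $A$. At most $|\Omega|/m$ of them fail \eqref{eq:pattern}. Breaking these into singletons leaves at most $2|\Omega|=2|A|/m$ cells.
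\end{proof}

\section{A finite compression construction}\label{sec:compression}

Let $\K$ be $\mathbb R$ or $\mathbb C$. We first work with the exponents of the eventual weights.

\begin{defin}
A \emph{weighted set} is a finite set $Z$ together with a bounded nondecreasing sequence $(\alpha_k(z))_{k\ge1}$ of nonnegative integers for each $z\in Z$. A linear map $T:\K^Z\to\K^{Z'}$ has \emph{order at most $r$} if
\[
T_{z'z}\ne0\quad\Longrightarrow\quad\alpha_k(z')\le\alpha_{k+r}(z)\ \text{ for all }k.
\]
Given a triple $h=(h_0,h_1,h_2)$ of integers at least $2$, put $\kappa=h_0+h_1+h_2$ and divide $[\kappa]$ into consecutive intervals $J_0,J_1,J_2$ of lengths $h_0,h_1,h_2$. A point $z$ is \emph{steep} if $\alpha_1(z)<\dots<\alpha_\kappa(z)$. It is \emph{flat} if $k\mapsto\alpha_k(z)$ is constant on at least one of $J_0,J_1,J_2$.
\end{defin}

Maps of order at most $r$ form a vector space, and orders add under composition. The next proposition is the main step. It exhibits many steep points as a retract of a weighted set with few points that are not flat.

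\begin{prop}\label{prop:compression}
For every $h$ there are weighted sets $A$ and $W=B\sqcup A'\sqcup A''$, and maps $I:\K^A\to\K^W$ and $R:\K^W\to\K^A$ of order at most $2$, such that:
\begin{enumerate}
\item[(i)] $RI=1$;
\item[(ii)] all points of $A$ and $B$ are steep, the weights on $A'$ are constant on $J_1$, and the weights on $A''$ are constant on $J_2$;
\item[(iii)] $h_0|B|<|A|$;
\item[(iv)] $\sum_{y\in B}(IR)_{yy}=|A|$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $d=h_1+h_2$ and $m=2dh_0+1$. Take $A$ and $\Sigma$ from Lemma~\ref{lem:packing} with $L=2d^2$, and write
\[
\Sigma(x)=\{s_1(x)<\dots<s_{d^2}(x)<t_1(x)<\dots<t_{d^2}(x)\}.
\]

\emph{Step 1: the partitions.}
For each $j\in[d]$, order the $mL$ symbols $s_k^i,t_k^i$, where $k\in[d^2]$ and $i\in[m]$, lexicographically by the keys
\[
s_k^i\mapsto\Bigl(0,\Bigl\lceil\frac{k-j}d\Bigr\rceil,i,k\Bigr),
\qquad
t_k^i\mapsto\Bigl(1,\Bigl\lceil\frac{k-j}d\Bigr\rceil,-i,k\Bigr).
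\]
Thus the $m$ sequences are interlaced in blocks of length $d$ that end at indices congruent to $j$, with opposite orders in the two halves. Let $\tau_i$ be the set of ranks of the symbols with superscript $i$. The lemma yields a partition $\cP_j$ of $A$ with at most $2|A|/m$ cells. Order each cell of the form \eqref{eq:pattern} by $x_1\prec_j\dots\prec_jx_m$.

Let $x,x'$ lie in one cell of $\cP_j$. Whenever the indices belong to $[d^2]$, comparison of the keys gives
\begin{equation}\label{eq:any}
s_k(x')<s_{k+d}(x),\qquad t_k(x')<t_{k+d}(x).
\end{equation}
If $k\equiv j\pmod d$, it gives the sharper inequalities
\begin{equation}\label{eq:step}
s_k(x')<s_{k+1}(x),\qquad t_k(x')<t_{k+1}(x),
\end{equation}
and also
\begin{equation}\label{eq:gain}
\begin{aligned}
s_k(x')&<s_{k+1-d}(x)&&\text{if }x'\prec_jx,\\
t_k(x')&<t_{k+1-d}(x)&&\text{if }x\prec_jx'.
\end{aligned}
\end{equation}

\emph{Step 2: the weights on $A$.}
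Fix an integer $D$ larger than every $h_0+t_{d^2}(x)$. Set $\alpha_k(x)=k$ for $k\in J_0$, set $\alpha_k(x)=D$ for $k>\kappa$, and put
\[
\begin{aligned}
\alpha_{h_0+n}(x)&=h_0+s_{1+nd}(x)&&(1\le n\le h_1),\\
\alpha_{h_0+h_1+n}(x)&=h_0+t_{1+nd}(x)&&(1\le n\le h_2).
\end{aligned}
\]
Every point of $A$ is steep. Suppose that $x,x'\in A$ satisfy
\begin{equation}\label{eq:criterion}
s_{1+nd}(x')\le s_{1+(n+1)d}(x),\quad t_{1+nd}(x')\le t_{1+(n+1)d}(x)
\quad(1\le n\le d-2).
\end{equation}
Since $h_1,h_2\le d-2$, it follows that
\begin{equation}\label{eq:orderone}
\alpha_k(x')\le\alpha_{k+1}(x)\qquad\text{for all }k.
\end{equation}
At the last index of $J_1$ we use here that $s_{1+(h_1+1)d}(x)<t_{1+d}(x)$. By \eqref{eq:any}, inequality \eqref{eq:orderone} holds for any two points of a cell.

\emph{Step 3: chains.}
A \emph{chain} of length $j\le d$ is a sequence $x_0,\dots,x_j$ in which $x_{i-1}$ and $x_i$ are distinct points of one cell of $\cP_i$, for each $i\in[j]$. Along a chain, \eqref{eq:step} gives
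\[
s_{1+nd}(x_0)<s_{2+nd}(x_1)<\dots<s_{1+j+nd}(x_j)\le s_{1+(n+1)d}(x_j),
\]
and likewise for $t$. Hence \eqref{eq:orderone} holds with $x'=x_0$ and $x=x_j$.

Call a chain of length $d$ \emph{ascending} if $x_{i-1}\prec_ix_i$ for at least $h_1$ values of $i$. For such a chain, start from the index $1+h_1d$, use \eqref{eq:gain} at exactly $h_1$ of those steps, and use \eqref{eq:step} at all other steps. After $i$ steps, $q$ of which used \eqref{eq:gain}, the index is $1+i+(h_1-q)d$. It lies in $[d^2]$ and has the residue needed for the next step. We end with $s_{1+h_1d}(x_0)<s_{1+d}(x_d)$, that is,
\begin{equation}\label{eq:gapone}
\alpha_{\max J_1}(x_0)<\alpha_{\min J_1}(x_d).
\end{equation}
Every other chain of length $d$ has at least $h_2$ steps with $x_i\prec_ix_{i-1}$. The same argument for $t$ gives
\begin{equation}\label{eq:gaptwo}
\alpha_{\max J_2}(x_0)<\alpha_{\min J_2}(x_d).
\end{equation}

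\emph{Step 4: the operators.}
Let $N_j$ be the matrix on $A$ with entry $1$ at pairs in the same cell of $\cP_j$ and entry $0$ elsewhere. Put $G_j=1-N_j$. The $(x_0,x_j)$ entry of $G_1\cdots G_j$ is $(-1)^j$ times the number of chains of length $j$ from $x_0$ to $x_j$. Write $G_1\cdots G_d=G'+G''$, where $G'$ is the contribution of the ascending chains. Telescoping gives
\begin{equation}\label{eq:telescope}
1=\sum_{j=1}^dG_1\cdots G_{j-1}N_j+G'+G''.
\end{equation}

Let $B=\cP_1\sqcup\dots\sqcup\cP_d$, and give each cell the weights of one of its members. Then $|B|\le2d|A|/m$, which proves (iii). Let $A'$ be a copy of $A$ with $\alpha_k$ lowered to $\alpha_{\min J_1}$ for $k\in J_1$. Let $A''$ be a copy with $\alpha_k$ lowered to $\alpha_{\min J_2}$ for $k\in J_2$. Then (ii) holds. Writing $\mathbf 1_C\in\K^A$ for the indicator of a cell, define
\[
\begin{aligned}
I\xi&=\Bigl(\Bigl(\sum_{x\in C}\xi_x\Bigr)_{C\in B},\ \xi,\ \xi\Bigr),\\
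R(\beta,\xi',\xi'')&=\sum_{j=1}^d\sum_{C\in\cP_j}\beta_C\,G_1\cdots G_{j-1}\mathbf 1_C+G'\xi'+G''\xi''.
\end{aligned}
\]
Assertion (i) is \eqref{eq:telescope}.

By Steps~2 and~3, $I$ has order at most $1$, and the restriction of $R$ to $\K^B$ has order at most $2$. The map $G':\K^{A'}\to\K^A$ has order at most $1$: use \eqref{eq:orderone} when $k+1\notin J_1$, and \eqref{eq:gapone} when $k+1\in J_1$. Similarly, \eqref{eq:orderone} and \eqref{eq:gaptwo} show that $G'':\K^{A''}\to\K^A$ has order at most $1$.

Finally, \eqref{eq:gapone} and \eqref{eq:gaptwo} exclude $x_0=x_d$. Thus $G'$ and $G''$ have zero diagonal, and
\[
\sum_{y\in B}(IR)_{yy}=\tr(R\chi_BI)=\tr(1-G'-G'')=|A|.\qedhere
\]
\end{proof}

We now use copies of $W$ to carry $A$ from steep weights to flat ones.

\begin{cor}\label{cor:shift}
For every $h$ there are weighted sets $X\supseteq A$ and $Y$ and an invertible map $U:\K^X\to\K^Y$ such that $U$ and $U^{-1}$ have order at most $4$, and fewer than $|A|$ points of $Y$ are not flat.
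\end{cor}

\begin{proof}
For a weighted set $Z$ and $0\le p\le h_0$, let $Z^p$ be a copy with $\alpha_1,\dots,\alpha_p$ replaced by $0$. Suppose that $T:\K^Z\to\K^{Z'}$ has order at most $r$, where $r\ge1$. If $|p-p'|\le1$, it still has order at most $r$ as a map from $\K^{Z^p}$ to $\K^{(Z')^{p'}}$. Indeed, the required inequality is trivial for $k\le p'$, and it is unchanged for $k>p'$ because then $k+r>p$.

Put $q=h_0-1$ and
\[
X=A^0\sqcup W^1\sqcup\dots\sqcup W^q,\qquad
Y=W^1\sqcup\dots\sqcup W^q\sqcup A^{h_0}.
\]
With the complementary projections $P=IR$ and $Q=1-P$, define
\[
U(\xi,\eta_1,\dots,\eta_q)
=(I\xi+Q\eta_1,\ P\eta_1+Q\eta_2,\ \dots,\ P\eta_{q-1}+Q\eta_q,\ R\eta_q).
\]
Since $RI=1$, its inverse is
\[
(\zeta_1,\dots,\zeta_q,\xi)\longmapsto
(R\zeta_1,\ Q\zeta_1+P\zeta_2,\ \dots,\ Q\zeta_{q-1}+P\zeta_q,\ Q\zeta_q+I\xi).
\]
Both maps have order at most $4$. The weights on $A^{h_0}$ are constant on $J_0$. Hence every point of $Y$ outside the $q$ copies of $B$ is flat, and $q|B|<|A|$.
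\end{proof}

\section{Construction of the nuclear K\"othe spaces}\label{sec:kothe}

Choose a sequence of triples $h^{(n)}$ in which every triple occurs infinitely often. Add a subscript $n$ to the objects constructed in Section~\ref{sec:compression} for $h^{(n)}$, and put
\[
Z_n=X_n\sqcup Y_n\sqcup W_n,\qquad Z=\bigsqcup_{n\ge1}Z_n.
\]
For points of $Z_n$, the words steep and flat refer to $h^{(n)}$. From now on, $A$, $X$, $Y$, and $W$ denote the unions of the corresponding sets over all $n$. Define
\[
a_k(z)=M_n^k\Lambda_n^{\alpha_k(z)},\qquad z\in Z_n,
\]
where $M_1,\Lambda_1,M_2,\Lambda_2,\dots$ are chosen in this order as follows. The number $M_n$ exceeds the $\ell^1$ operator norms of $U_n$, $U_n^{-1}$, $I_n$, and $R_n$, and satisfies
\begin{equation}\label{eq:M}
M_n\ge2^n|Z_n|\Bigl(1+\sum_{p<n}p^2\sum_{z\in Z_p}a_{\kappa_p}(z)\Bigr).
\end{equation}
The number $\Lambda_n$ satisfies
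\begin{equation}\label{eq:Lambda}
\Lambda_n>2n^2|Z_n|\Bigl(|Z_n|M_n^{\kappa_n}+\sum_{p<n}\sum_{z\in Z_p}a_{\kappa_n}(z)\Bigr).
\end{equation}

For $S\subseteq Z$, let $\lambda(S)$ be the K\"othe space of all $\xi\in\K^S$ such that
\[
\|\xi\|_k=\sum_{z\in S}|\xi(z)|a_k(z)<\infty\qquad\text{for every }k.
\]
It is a Fr\'echet space with basis $(e_z)_{z\in S}$. Since
\[
\sum_{z\in Z}\frac{a_k(z)}{a_{k+1}(z)}\le\sum_n\frac{|Z_n|}{M_n}\le1,
\]
it is nuclear by the Grothendieck--Pietsch criterion \cite[Chapter~28]{MV97}.

If maps $T_n$ between subsets of $Z_n$ have order at most $4$ and $\ell^1$ operator norm at most $M_n$, then $\|T_ne_z\|_k\le a_{k+4}(z)$. Their direct sum is therefore continuous. We obtain an isomorphism and two continuous maps
\begin{equation}\label{eq:maps}
U:\lambda(X)\to\lambda(Y),\qquad
I:\lambda(A)\to\lambda(W),\qquad R:\lambda(W)\to\lambda(A),
\end{equation}
with $RI=1$.

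All the obstructions come from one estimate. Let $\mathcal S_n$ be the set of pairs $(z,z')$ such that $z$ is a steep point of $Z_n$ and $z'$ is either a flat point of $Z_n$ or a point of $Z\setminus Z_n$.

\begin{lem}\label{lem:separation}
For every continuous operator $H$ on $\lambda(Z)$, there is $n$ such that
\[
\sum_{(z,z')\in\mathcal S_n}|H_{zz'}H_{z'z}|<1.
\]
\end{lem}

\begin{proof}
Choose $\ell(k)\ge k$ and $C_k$ with $\|H\xi\|_k\le C_k\|\xi\|_{\ell(k)}$. Define a triple $h$ by requiring, successively, that each of $J_0,J_1,J_2$ have the form
\[
\{i,i+1,\dots,\ell(\ell(i)+1)\}.
\]
Take $n\ge\max_{k\le\kappa}C_k$ with $h^{(n)}=h$. For $k\le\kappa$ we have $|H_{z'z}|a_k(z')\le n\,a_{\ell(k)}(z)$. Hence, for $i,j\le\kappa$,
\begin{equation}\label{eq:twoway}
|H_{zz'}H_{z'z}|\le n^2\,\frac{a_{\ell(i)}(z)}{a_j(z)}\cdot\frac{a_{\ell(j)}(z')}{a_i(z')}.
\end{equation}
Let $(z,z')\in\mathcal S_n$. There are three cases.

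If $z'\in Z_n$ has constant weights on $J_\nu$, take $i=\min J_\nu$ and $j=\ell(i)+1$. The first quotient in \eqref{eq:twoway} is at most $\Lambda_n^{-1}$ because $z$ is steep. The second is at most $M_n^\kappa$ because $\ell(j)=\max J_\nu$.

If $z'\in Z_p$ with $p<n$, take $i=1$ and $j=\ell(1)+1$. The quotients are at most $\Lambda_n^{-1}$ and $a_\kappa(z')$. By \eqref{eq:Lambda}, these first two cases together contribute less than $1/2$.

If $z'\in Z_p$ with $p>n$, take $j=1$ and $i=\ell(1)+1$. The quotients are at most $a_\kappa(z)$ and $M_p^{-1}$. By \eqref{eq:M}, this case contributes at most $\sum_{p>n}2^{-p}\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frechet}]
(a) Consider the bases $(Ue_x)_{x\in X}$ and $(e_y)_{y\in Y}$ of $\lambda(Y)$. If they were quasi-equivalent, there would be an isomorphism $T:\lambda(X)\to\lambda(Y)$ of the form $Te_x=c_xe_{\pi(x)}$, with $\pi$ a bijection. Let $H$ act as $T$ on $\lambda(X)$, as $T^{-1}$ on $\lambda(Y)$, and as $0$ on $\lambda(W)$. Then
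\[
H_{x\pi(x)}H_{\pi(x)x}=1,\qquad x\in X.
\]
For the $n$ given by Lemma~\ref{lem:separation}, no pair $(x,\pi(x))$ lies in $\mathcal S_n$. Thus $\pi$ maps the steep set $A_n$ injectively into the points of $Y_n$ that are not flat. This contradicts Corollary~\ref{cor:shift}.

(b) Let $Q=1-IR$. By \eqref{eq:maps},
\[
\lambda(W)=E_1\oplus E_2,\qquad
E_1=I\lambda(A)\cong\lambda(A),\qquad E_2=Q\lambda(W).
\]
In particular, $E_1$ has a basis. Suppose that $T:\lambda(A)\to\lambda(S)$ is an isomorphism for some $S\subseteq W$. Let $H$ act as $T$ on $\lambda(A)$, as $T^{-1}$ on $\lambda(S)$, and as $0$ on the other coordinates. The numbers $\omega_{xy}=H_{xy}H_{yx}$, for $x\in A$ and $y\in S$, sum to $1$ along every row and every column. Therefore
\[
|A_n|-|B_n\cap S|
=\sum_{x\in A_n}\ \sum_{y\in S\setminus B_n}\omega_{xy}
-\sum_{y\in B_n\cap S}\ \sum_{x\in A\setminus A_n}\omega_{xy}.
\]
The pairs $(x,y)$ in the first sum and $(y,x)$ in the second are distinct elements of $\mathcal S_n$. By Lemma~\ref{lem:separation}, the right side has modulus less than $1$ for some $n$. The left side is a positive integer, a contradiction.

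Finally, suppose that $E_2$ has a basis $(f_i)$. Let $f_i^*$ be the coefficient functionals composed with $Q$. By the Dynin--Mityagin theorem, every basis of a nuclear Fr\'echet space is absolute \cite[Chapter~28]{MV97}. Thus for each $k$ there are $C$ and $l$ with
\[
\sum_i|f_i^*(\xi)|\,\|f_i\|_k\le C\|\xi\|_l,\qquad\xi\in\lambda(W).
\]
It follows that the matrix
\[
H_{y'y}=\sum_i|f_i^*(e_y)|\,|f_i(y')|,\qquad y,y'\in W,
\]
satisfies $\|He_y\|_k\le Ca_l(y)$. Extended by zero, it defines a continuous operator on $\lambda(Z)$. Take $n$ from Lemma~\ref{lem:separation} and put
\[
\sigma_i=\sum_{y\in B_n}f_i^*(e_y)f_i(y).
\]
Since $f_i^*(f_i)=1$, the corresponding sum over $W\setminus B_n$ equals $1-\sigma_i$. Consequently,
\[
\sum_i|\sigma_i(1-\sigma_i)|
\le\sum_{y\in B_n}\ \sum_{y'\in W\setminus B_n}H_{y'y}H_{yy'}<1.
\]
Every scalar $\sigma$ satisfies $\operatorname{Re}\sigma\ge-|\sigma(1-\sigma)|$, because $|1-\sigma|\ge1$ when $\operatorname{Re}\sigma<0$. Hence $\operatorname{Re}\sum_i\sigma_i>-1$. On the other hand, $Qe_y=\sum_if_i^*(e_y)f_i$, so Proposition~\ref{prop:compression}(iii) and~(iv) give
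\[
\sum_i\sigma_i=\sum_{y\in B_n}Q_{yy}=|B_n|-|A_n|\le-1.
\]
This contradiction shows that $E_2$ has no basis.
\end{proof}

\begin{rem}
The identities \eqref{eq:factor} and \eqref{eq:telescope} have the same shape. Each writes the identity of $\K^A$ as an operator factoring through a second index set, plus two errors that are controlled in different norms. In the Banach case, each error is also bounded in the other norm, so interpolation forces Hall's inequality. In the Fr\'echet case, each error may lose one index on the stretch where the other gains. Proposition~\ref{prop:compression} shows that this loss cannot be absorbed, however large the gains are.
\end{rem}

\end{document}
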